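# Coverings of Drinfeld space and categorical $p$-adic Langlands for $\mathrm{GL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a supercuspidal representation of $\mathrm{GL}_n(F)$, where $n$ and the $p$-adic field $F$ are arbitrary. The de Rham Galois parameters attached to $\pi$, with fixed regular weights, form a flag variety inside a Grothendieck resolution. We construct a fully faithful functor from coherent complexes supported on this flag variety to sheaves on a locally analytic version of $\mathrm{Bun}_n$. It sends the structure sheaf to $\pi$, and the universal flag to the Hodge filtration of the de Rham complex of the Drinfeld tower. As applications, we compute all extension groups between the locally analytic representations in that complex, and we attach to each Hodge filtration a complex of locally analytic representations which determines it.

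## 1 Introduction

### 1.1 The $p$-adic local Langlands correspondence

A de Rham representation of $\mathrm{Gal}_F$ amounts to a Weil–Deligne representation together with Hodge filtrations. The classical correspondence sees only the first datum, and the $p$-adic correspondence should see both. For $\mathrm{GL}_2(\mathbb Q_p)$ the latter was constructed by Colmez [Co]. Emerton, Gee and Hellmann [EGH] conjecture that in general it takes the form of fully faithful functors from Banach, or locally analytic, representations to coherent sheaves on stacks of Galois parameters. The Banach version for $\mathrm{GL}_2(\mathbb Q_p)$ is the subject of [DEG].

For supercuspidal representations of $\mathrm{GL}_2(\mathbb Q_p)$, the filtrations form a projective line. Dospinescu and Le Bras [DL] found the corresponding representations in the de Rham complex of the Drinfeld tower. Pei [Pei] then defined functors to sheaves on this line, which send the supercuspidal representation, the dual of the space of differential forms, and Colmez's representations to $\mathcal O(-1)$, $\mathcal O$ and skyscrapers.

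Groups $\mathrm{Ext}^1$ for $\mathrm{GL}_2$ were computed by Ding [Di] and Su [Su]. Li, Su and Wu [LSW] prove duality and finiteness theorems, and announce as future work a description of the derived category generated by these representations of $\mathrm{GL}_2(\mathbb Q_p)$. We prove a fully faithful derived correspondence for every $n$ and $F$.

### 1.2 A functor from sheaves to representations

Put $G=\mathrm{GL}_n(F)$ with $n\ge2$, and $C=\mathbb C_p$. Let $\Sigma$ consist of one embedding $F\to C$, or of all of them. Accordingly, "locally analytic" means locally $F$-analytic or locally $\mathbb Q_p$-analytic.

Let $\pi$ be an irreducible smooth supercuspidal representation of $G$ over $C$. Let $M$ be the $n$-dimensional space of its Langlands parameter, and $\operatorname{Spec}Z\cong\mathbb G_m$ the variety of its unramified twists. Let $\mathcal B$ be the flag variety of $M$, and $\tilde{\mathfrak g}$ the variety of pairs consisting of a flag and an endomorphism preserving it. Put
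$$\mathfrak X_0=\mathcal B^\Sigma\times\operatorname{Spec}Z\ \subset\ \mathfrak X=\tilde{\mathfrak g}^\Sigma\times\operatorname{Spec}Z .$$
When $\Sigma$ contains all embeddings, $\mathfrak X_0$ parametrizes the de Rham $(\varphi,\Gamma)$-modules with the inertial type of $\pi$ and fixed regular weights. The completed local rings of $\mathfrak X$ along $\mathfrak X_0$ are their full deformation rings (Appendix A). We regard sheaves on $\mathcal B^\Sigma$ as sheaves on $\mathfrak X$, placed over the point $z\in\operatorname{Spec}Z$ given by $\pi$.

On the automorphic side we use a locally analytic version $\mathrm{Bun}^{\rm la}$ of the stack of rank $n$ bundles on the Fargues–Fontaine curve (§2.3). It has an open substack $j:*/G^{\rm la}\to\mathrm{Bun}^{\rm la}$. Sheaves on this substack form the derived category $D^{\rm la}(G)$ of solid locally analytic representations.

**Theorem 1.2.1** (Theorem 5.2.1). *Let $W$ be an irreducible algebraic representation of $\mathrm{GL}_{n,C}^\Sigma$. There is an exact fully faithful functor*
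$$\Phi:D^b_{\mathfrak X_0}(\mathrm{Coh}\,\mathfrak X)\longrightarrow D(\mathrm{Bun}^{\rm la})$$
*such that $\Phi(\mathcal O_{\mathcal B^\Sigma})=j_!(\pi\otimes W)$.*

### 1.3 The de Rham complex of the Drinfeld tower

Take $|\Sigma|=1$ and $W$ trivial. Let $\mathcal U_1\subset\dots\subset\mathcal U_n=M\otimes\mathcal O$ be the universal flag and $\mathcal L_k=\mathcal U_k/\mathcal U_{k-1}$. Let $\mathcal V$ be the flat bundle on Drinfeld space $\mathrm{Dr}\subset\mathbf P^{n-1}$ which the Drinfeld tower attaches to the Jacquet–Langlands transfer $\mathrm{JL}(\pi)$. Put $\Omega^i[\pi]=H^0(\mathrm{Dr},\Omega^i\otimes\mathcal V^\vee)$.

**Theorem 1.3.1** (Proposition 5.3.1). *The functor $\Phi$ sends the universal flag to the Hodge filtration:*
$$\Phi(\mathcal U_k)=j_!R\Gamma_c(\mathrm{Dr},\Omega^{\ge n-k}\otimes\mathcal V)[n-1],\qquad \Phi(\mathcal L_k)=j_!\,\Omega^{k-1}[\pi]^*[k-n].$$

**Theorem 1.3.2** (Corollary 6.1.1). *The thick subcategory of $D^{\rm la}(G)$ generated by $\pi$ and the $\Omega^i[\pi]^*$ embeds fully faithfully in $D^b(\mathrm{Coh}\,\mathfrak X)$. All extension groups between these representations are cohomology groups of explicit bundles on $\mathcal B$.*

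For $n=2$, twisting by $\mathcal O(-1)$ and taking $H^0$ gives Pei's list of sheaves.

### 1.4 Representations attached to Hodge filtrations

For general $\Sigma$ and $W$, and $x\in\mathcal B^\Sigma(C)$, put $\Pi(x)=j^*\Phi(C_x)\in D^{\rm la}(G)$.

**Theorem 1.4.1** (Corollary 6.2.1). *The space $\mathrm{Hom}_G(\pi\otimes W,\Pi(x))$ is a line, and $\Pi(x)$ determines $x$.*

**Remark 1.4.2.** We do not prove in general that $\Pi(x)$ lies in degree $0$, is admissible, or occurs in completed cohomology. We do not treat Banach representations.

The proof is local. By Beilinson–Bernstein localization, locally analytic representations become de Rham sheaves on the stack of *parabolic* bundles. The affine Hecke category acts there, and we compute the category it generates from $\pi$. Motives supply the Hecke eigenproperty of $\pi$, and the weights needed to pass from Ext groups to an equivalence.

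The main external inputs are Scholze's motivic spectral action [S2], analytic de Rham stacks [ABLRS], and Aoki's realization [Ao]. We state them in §2. The stack $\mathrm{Bun}^{\rm la}$ and the form of localization we use follow Scholze's work on real groups [S3] and the programme of Anschütz, Le Bras, Rodríguez Camargo and Scholze (see [ALRS]). Sections 3 and 4 adapt to $B_{\rm dR}$-lattices an equivalence of Arkhipov–Bezrukavnikov–Ginzburg [ABG], in the form given by Mautner–Riche [MR], using the tilting objects of Bezrukavnikov–Mirković [BM]. The de-equivariantization in §5 is that of Arkhipov–Gaitsgory [AG].

## Notations

Derived categories are stable $\infty$-categories. "Generated" means under cones, shifts and direct summands.

Let $G^0=\det^{-1}(\mathcal O_F^\times)$. Let $\tilde\pi$ be the compact induction to $G$ of an irreducible constituent of $\pi|_{G^0}$. It is a finitely generated projective smooth representation. We have $\mathrm{End}(\tilde\pi)=Z\cong C[u^{\pm1}]$ and $\tilde\pi\otimes^L_ZC_z=\pi$.

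Put $\hat G=\mathrm{GL}(M)$, $\mathfrak g=\mathrm{End}(M)$ and $S=\mathcal O(\mathfrak g)$. The varieties $\tilde{\mathfrak g}\supset\tilde{\mathcal N}$ are the total spaces of the bundles $\mathfrak b\supset\mathfrak n$ of Borel subalgebras and their nilradicals on $\mathcal B$. On $\tilde{\mathfrak g}$, the tautological endomorphism $\xi$ of $M\otimes\mathcal O$ acts on $\mathcal L_k$ by a function $y_k$.

Put $R=C[y_1,\dots,y_n]$, with fraction field $Q$. Linear forms have degree $1$, and $N\langle1\rangle_k=N_{k+1}$ for a graded module $N$. For motives, $\langle k\rangle=(k)[2k]$.

## 2 Preliminaries

### 2.1 Motives and de Rham stacks after Scholze and Aoki

Stacks are v-stacks over $*=\operatorname{Spd}C$. Let $D_{\rm mot}(X)$ be the category of Berkovich motives with coefficients in the abstract field $C$ [S1], [S2, §2]. It has six operations, excision, homotopy invariance, purity, Chern classes and the projective bundle formula.

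The algebra $\bigoplus_kR\Gamma(*,\mathbf 1(k))$ is an exterior algebra on one class of degree $1$ and weight $1$, the Kummer class of $p$ [S2, §4]. We kill this class by forming the commutative algebra
$$\mathrm{Log}=\mathbf 1\otimes_{\mathrm{Sym}(\mathbf 1(-1)[-1])}\mathbf 1,$$
where one map is given by the class and the other by zero. Let $\mathbf M(X)$ be the category of Log-modules in $D_{\rm mot}(X)$. It inherits the properties above, and
$$R\mathrm{Hom}_{\mathbf M(*)}(\mathbf 1,\mathbf 1(k))=\begin{cases}C&k=0,\\0&k\ne0.\end{cases}\tag{1}$$

Write $X^{\rm dR}$ for the analytic de Rham stack over $C$ of the restriction of $X$ to the quasi-finite-dimensional site. By [ABLRS, §§1.2–1.3], this construction commutes with limits and colimits. It takes proper and smooth maps of the kinds used below to cohomologically proper and smooth maps. The category $D((*/G)^{\rm dR})$ consists of solid smooth representations.

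**Theorem 2.1.1** ([Ao, Theorem D and §1.3]; see also [S2, Remark 2.1]). *There are colimit-preserving symmetric monoidal functors $r:D_{\rm mot}(X)\to D(X^{\rm dR})$ with $r(\mathbf 1(1))\cong\mathbf 1$. They commute with pullback, extension by zero, and direct image along projective bundles.*

Aoki formulates this as a 2-functor on the 2-category of kernels, attached to a ring stack with an absolute value, here $(\mathbb A^1)^{\rm dR}$. The functors $r$ are induced on mapping categories, and extend to stacks by approximation and descent. The compatibilities hold because 2-functors preserve adjunctions.

The Kummer class realizes to zero. We may therefore choose an algebra map $r(\mathrm{Log})\to C$, and obtain functors $r:\mathbf M(X)\to D(X^{\rm dR})$ with the same properties.

### 2.2 Hecke eigensheaves after Fargues–Scholze

Let $\mathrm{Bun}$ be the stack of rank $n$ bundles on the Fargues–Fontaine curve of $F$. Each $\tau\in\Sigma$ defines a point $\infty_\tau$ of the curve. These points are distinct, and we fix a local parameter $t$ at each. Let $\mathcal H_{\rm sph}$ classify pairs $(L_0,L)$ of $B^+_{\rm dR}$-lattices in a rank $n$ module over $B_{\rm dR}$.

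**Theorem 2.2.1** ([FS], [S2, §§3–6]).

(i) *There is a monoidal Satake functor $V\mapsto\mathcal S_V$ from $\mathrm{Rep}\,\hat G$ to motives on $\mathcal H_{\rm sph}$. If $V$ is irreducible of highest weight $\mu$, the support of $\mathcal S_V$ is the closure of the stratum $\mu$.*

(ii) *Perfect complexes on the motivic stack $\mathrm{Par}$ of Langlands parameters act on motives on $\mathrm{Bun}$ over $\overline{\mathbb F}_p$. The Hecke operators, with any finite set of legs, are given by the tautological bundles, compatibly with tensor products.*

(iii) *The resulting maps from $\mathcal O(\mathrm{Par})$ to Bernstein centres are those of* [FS].

We normalize so that $\mathcal S_M$ is the unit on the locus where $L_0\subset L$ has colength one. This shifts the perverse normalization by $(1-n)\deg V$. All cohomology is then even, so operators at distinct points commute without signs. Depending on conventions, $M$ may be replaced by its dual, which does not change $\mathcal B$.

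**Proposition 2.2.2.** *There is $\mathcal A=\bigoplus_d\mathcal A_d\in\mathbf M(\mathrm{Bun})$, with an action of $Z$ and with $\mathcal A_d$ supported on bundles of degree $d$, such that:*

(i) *$\mathcal A_0=j_!\tilde\pi$.*

(ii) *There are $Z$-linear isomorphisms $\alpha_V:\mathcal S_V\star\mathcal A\cong V\otimes\mathcal A$ for $V\in\mathrm{Rep}\,\hat G^\Sigma$, natural in $V$ and compatible with tensor products. The convolution takes place at the points $\infty_\tau$.*

(iii) *$\mathcal A_1$ is extended by zero from the semistable point. There, $r\mathcal A_1\otimes_Z^LC_z\cong\mathrm{JL}(\pi)[m]$ for some integer $m$.*

(iv) *For all $d$, both $\bigoplus_kR\mathrm{Hom}(\mathcal A_d,\mathcal A_d\langle k\rangle)$ and $R\mathrm{End}(r\mathcal A_d)$ are equal to $Z$.*

*Proof.* We follow the $\ell$-adic construction of [AL]. For $G$ and its inner forms, the Fargues–Scholze parameters are the usual semisimple ones [FS, IX.7.4], [HKW]. So the parameter of $\pi$ is irreducible.

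Its unramified twists form a component $\mathrm{Par}_\pi$ on which the monodromy vanishes. The coarse space of this component is a smooth curve onto which $\operatorname{Spec}Z$ maps bijectively, so it is $\operatorname{Spec}Z$. This curve has trivial Brauer and Picard groups. Hence, relative to the base recording Tate twists, $\mathrm{Par}_\pi=\operatorname{Spec}Z\times B\mathbb G_m$, and the tautological bundle is $M\otimes\chi$ for a line bundle $\chi$ of weight one.

On the direct factor cut out by $\mathrm{Par}_\pi$, the Hecke operator of a homogeneous $V$ is therefore $V\otimes\chi_1^{\deg V}$, where $\chi_1=\chi[1-n]$. Define $\mathcal A_d=\chi_1^{-d}(j_!\tilde\pi)$, pulled back to $C$ and tensored with Log. This gives (i) and (ii).

The factor vanishes on non-basic strata, since their parameters are reducible [FS, IX.7.2]. In degrees $0$ and $1$ it is thus given by the Bernstein blocks of $\pi$ and $\mathrm{JL}(\pi)$. Each is the category of motives with a $Z$-action, and the linear equivalence $\chi_1$ between them is given by an invertible object. After specialization at $z$, this object realizes to an invertible solid $C$-module, which is a shift of $C$. This proves (iii).

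For $d=0$, (iv) follows from (1), because $\tilde\pi$ is finitely generated and projective. The functor $\mathcal S_M\star$ at one point and its adjoint $\mathcal S_{M^*}\star$ are push-pull functors along projective bundles, so they commute with $r$. By (ii), adjunction gives
$$M^*\otimes R\mathrm{End}(r\mathcal A_d)\cong M^*\otimes R\mathrm{End}(r\mathcal A_{d+1}).$$
By induction each $R\mathrm{End}(r\mathcal A_d)$ is a $Z$-algebra which is projective of rank one, hence is $Z$. The motivic statement follows in the same way. ∎

### 2.3 Locally analytic representations and localization

Let $\mathbf H$ be the analytic group $\mathrm{GL}_{n,C}^\Sigma$, with Borel subgroup $\mathbf B$ and torus $\mathbf T$. Put $\mathcal F\ell=\mathbf H/\mathbf B$ and $N=\dim\mathcal F\ell$. The fibres $\mathcal E(\infty_\tau)/\mathcal E$ define a map $\mathrm{Bun}\to*/\mathbf H$. Let $q:Y\to\mathrm{Bun}$ be the associated flag bundle, and $\gamma:\tilde Y\to Y$ the $\mathbf T$-torsor trivializing the graded lines. Define
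$$\mathrm{Bun}^{\rm la}=\mathrm{Bun}^{\rm dR}\times_{*/\mathbf H^{\rm dR}}*/\mathbf H,\quad Y^{\rm la}=Y^{\rm dR}\times_{*/\mathbf B^{\rm dR}}*/\mathbf B,\quad Y^\sharp=Y^{\rm dR}\times_{*/\mathbf T^{\rm dR}}*/\mathbf T .$$

The preimage of $G$ under $\mathbf H\to\mathbf H^{\rm dR}$ is its overconvergent neighbourhood $G^{\rm la}$, whose functions are the locally analytic ones. So the trivial bundle gives an open substack $*/G^{\rm la}$ of $\mathrm{Bun}^{\rm la}$, and $D(*/G^{\rm la})=D^{\rm la}(G)$ by [RJRC].

There are natural maps
$$\mathrm{Bun}^{\rm la}\xleftarrow{\ a\ }Y^{\rm la}\xrightarrow{\ b\ }Y^\sharp\xrightarrow{\ g\ }Y^{\rm dR},\qquad \tilde Y^{\rm dR}\longrightarrow Y^\sharp,$$
and $a$ is a bundle with fibre $\mathcal F\ell$. Let $\mathcal N$ be the equivariant line bundle with $R\Gamma(\mathcal F\ell,\mathcal N)[N]=W$. Put
$$\Gamma=a_*(\mathcal N\otimes b^*(-))[N].$$

**Lemma 2.3.1.** *On the subcategory of $D(Y^\sharp)$ generated by the image of $g^*$, both $\Gamma$ and the pullback to $\tilde Y^{\rm dR}$ are fully faithful.*

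*Proof.* For the pullback, we need $g_*g^*A\to\gamma_*\gamma^*A$ to be invertible. Locally on $Y^{\rm dR}$, this map is $A$ tensored with $R\Gamma(\operatorname{Lie}\mathbf T)\to R\Gamma_{\rm dR}(\mathbf T)$, which is an isomorphism.

For $\Gamma$, descent lets us replace $\mathrm{Bun}^{\rm dR}$ by an affine space $X$ over which the $\mathbf H^{\rm dR}$-torsor is trivial. Then $\mathrm{Bun}^{\rm la}$ becomes $X/\mathbf H^\dagger$, where $\mathbf H^\dagger$ is the germ at the identity. The stack $Y^\sharp$ becomes the quotient of $X\times\mathcal F\ell$ by the overconvergent groupoid of the Atiyah algebroid of the $\mathbf T$-torsor.

Pullback to the corresponding quotients by formal groupoids is fully faithful, by the Poincaré lemma for germs [RC, §§4–5]. By GAGA, $\Gamma$ is therefore a restriction of the algebraic functor
$$R\Gamma(\mathcal F\ell,\mathcal N\otimes-)[N]:D(\widetilde{\mathcal D})\to D(U(\operatorname{Lie}\mathbf H)),$$
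tensored with $D(X)$. Here $\widetilde{\mathcal D}$ is the sheaf of universally twisted differential operators. The objects $g^*A$ lie in the subcategory generated under colimits and the action of $D(X)$ by the compact object $\mathcal D$.

Since $\mathcal N$ has nonzero cohomology, its parameter $\lambda$ is regular. By derived localization [BB], twisting by $\mathcal N$ identifies this subcategory with the one generated by $\mathcal D_\lambda$, and $R\Gamma(\mathcal D_\lambda)$ is the central reduction $U_\lambda$. The latter is also compact. Moreover
$$R\mathrm{End}_{\widetilde{\mathcal D}}(\mathcal D_\lambda)=R\mathrm{End}_U(U_\lambda).$$
Indeed both sides are computed by Koszul complexes, and the Harish-Chandra map is étale at $\lambda$. By compactness, full faithfulness persists after tensoring with $D(X)$. ∎

## 3 Coherent sheaves on the Grothendieck resolution

### 3.1 A category of graded modules

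Let $\mathscr G$ be the category of finite free graded $R$-modules $E$ equipped with a decomposition $E\otimes_RQ=\bigoplus_{\mu\in\mathbb Z^n}E^\mu$. Morphisms have degree $0$ and respect the decompositions, so Hom spaces are finite-dimensional.

For a permutation $w$, let ${}^wE$ be $E$ with $y_{w(k)}$ acting as $y_k$ did. Let $s_1,\dots,s_{n-1}$ be the simple transpositions and $c=s_1\cdots s_{n-1}$. Define
$$\theta_iE=R\otimes_{R^{s_i}}E,\qquad(\theta_iE)^\mu=E^\mu\oplus{}^{s_i}(E^{s_i\mu}),$$
$$\sigma E={}^cE,\qquad(\sigma E)^{c\mu+e_1}={}^c(E^\mu).$$
Then
$$\mathrm{Hom}(\theta_iE,E')=\mathrm{Hom}(E,\theta_iE'\langle1\rangle).\tag{2}$$
Indeed both sides consist of the $R^{s_i}$-linear maps $E\to E'$ whose $Q$-linear part preserves each $\mu$ and whose $s_i$-semilinear part sends $\mu$ to $s_i\mu$.

Put $E_k=R[\xi]/\prod_{l\le k}(\xi-y_l)$, where $E_k^{e_l}$ is the factor $\xi=y_l$. Since $E_n$ is defined over the symmetric polynomials, tensoring with $E_n$ commutes with $\theta_i$ and $\sigma$.

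### 3.2 Tilting objects after Bezrukavnikov–Mirković

Let $p_i:\tilde{\mathfrak g}\to\tilde{\mathfrak g}_i$ forget the $i$-th step of the flag, and put $\theta_i=p_i^*p_{i*}$. The relative dualizing sheaf of $p_i$ is trivial up to $\langle1\rangle$, so $\theta_i$ is self-adjoint up to $\langle1\rangle$.

The fibre product of $p_i$ with itself has one component besides the diagonal. Let $\mathsf T_i$ be the functor whose kernel is the structure sheaf of that component. The component is smooth, and proper and birational over each factor. Hence $\mathsf T_i\mathcal O=\mathcal O$ and $R\Gamma\circ\mathsf T_i=R\Gamma$.

**Theorem 3.2.1** ([BR, §1], [BM, §2.3]). *The $\mathsf T_i$ are equivalences. Up to grading shifts, the $\mathsf T_i$ and the functors $\mathcal L_k\otimes-$ satisfy the Bernstein relations of the extended affine braid group, with $\mathsf T_i\mathcal L_i\mathsf T_i\cong\mathcal L_{i+1}$. Up to grading shifts, there are triangles*
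$$\mathrm{id}\to\theta_i\to\mathsf T_i,\qquad\mathsf T_i^{-1}\to\theta_i\to\mathrm{id}.$$

Put $\sigma=\mathcal L_1\langle n-1\rangle\otimes\mathsf T_1\cdots\mathsf T_{n-1}$, the generator of length zero. Let $\mathscr T\subset D^b(\tilde{\mathfrak g}/\hat G\times\mathbb G_m)$ be the smallest full subcategory which contains $\mathcal O$ and is stable under the $\theta_i$, $\sigma^{\pm1}$, $\langle\pm1\rangle$, finite sums and summands.

The module $E_n$, with basis $1,\xi,\dots,\xi^{n-1}$, endomorphism $\xi$ and flag $\prod_{l>k}(\xi-y_l)E_n$, defines a map $\operatorname{Spec}R\to\tilde{\mathfrak g}$. It covers the regular locus of $\tilde{\mathfrak g}/\hat G$. Its automorphism group is the smooth group scheme $E_n^\times$, with generic fibre $\mathbb G_m^n$. Restriction therefore defines a functor $\kappa$ from equivariant vector bundles on the regular locus to $\mathscr G$. It is fully faithful, because commutation with a flat group scheme can be tested generically.

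The regular locus is $\mathfrak g_{\rm reg}\times_{\operatorname{Spec}R^{\mathfrak S_n}}\operatorname{Spec}R$. There $p_i$ is the quotient by $s_i$, and $\mathsf T_i=s_i^*$. So $\kappa$ is defined on $\mathscr T$ and commutes with $\theta_i$ and $\sigma$. Also $\kappa(\mathcal U_k)=E_k\langle k-n\rangle$.

**Proposition 3.2.2.**

(i) *For $\mathcal T,\mathcal T'\in\mathscr T$, the non-equivariant complex $R\mathrm{Hom}_{\tilde{\mathfrak g}}(\mathcal T,\mathcal T')$ is a finite free $S$-module in degree $0$.*

(ii) *$\kappa:\mathscr T\to\mathscr G$ is fully faithful.*

(iii) *$\mathscr T$ generates $D^b(\tilde{\mathfrak g}/\mathbb G_m)$.*

(iv) *$\mathscr T$ contains the $\mathcal U_k$ and is stable under tensoring with $\mathrm{Rep}\,\hat G$.*

*Proof.* (i) Ignore gradings. Write $\mathsf T_w$ for the positive lift of an element $w$ of the extended affine Weyl group. By one of the two triangles, $\theta_i\mathsf T_w\mathcal O$ is an extension of $\mathsf T_w\mathcal O$ and $\mathsf T_{s_iw}\mathcal O$. So each object of $\mathscr T$ is a summand of an iterated extension of objects $\mathsf T_w\mathcal O$.

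The complex $R\Gamma(\mathsf T_w\mathcal O)$ depends only on the double coset $\mathfrak S_nw\mathfrak S_n$. This coset contains a translation for which $\mathsf T_w=\bigotimes\mathcal L_k^{\lambda_k}$ with $\lambda_1\le\dots\le\lambda_n$. Such a line bundle has no higher cohomology on $\tilde{\mathcal N}$ [Br]. Filtering by powers of the ideal $(y_1,\dots,y_n)$ gives the same on $\tilde{\mathfrak g}$. By adjunction, every $R\mathrm{Hom}(\mathcal T,\mathcal T')$ lies in degree $0$.

By Grothendieck duality, its derived $S$-dual is $R\mathrm{Hom}(\mathcal T',\mathcal T)$, which also lies in degree $0$. It is therefore projective, hence graded free.

(ii) The complement of $\mathfrak g_{\rm reg}$ has codimension $3$. By (i), restriction to the regular locus does not change Hom.

(iii) The generated subcategory is stable under $\mathsf T_i^{\pm1}$ and $\sigma^{\pm1}$, hence under all $\mathcal L_k^{\pm1}$. Line bundles generate.

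(iv) We have $\mathcal U_1=\sigma\mathcal O\langle1-n\rangle$. For $k<n$ write $\mathcal U_{k+1}=p_k^*\mathcal U'$. The endomorphism $y_{k+1}-\xi$ of $\mathcal U_{k+1}$ factors through $\mathcal U_k$. This gives maps
$$\mathcal U'\to p_{k*}\mathcal U_k\langle1\rangle\to\mathcal U'\otimes(\mathcal O\oplus\mathcal Oy_{k+1})\langle1\rangle\to\mathcal U',$$
the last of which takes the coefficient of $y_{k+1}$. The composite is the identity, so $\mathcal U_{k+1}$ is a summand of $\theta_k\mathcal U_k\langle1\rangle$.

Thus $M\otimes\mathcal O\in\mathscr T$, and $\mathscr T$ is stable under $M\otimes-$. By (ii), $\det M\otimes\mathcal O$ is a twist of $\sigma^n\mathcal O$. Hence $\mathscr T$ is also stable under $(\det M)^{-1}\otimes-$. ∎

## 4 Motives on the local Hecke stack

### 4.1 Even motives

Let $\mathcal H$ classify a lattice $L$ together with a complete chain of lattices $L_\bullet$, where $L_k\subset L_{k+1}$ and $L_{k+n}=t^{-1}L_k$. Its cohomology is an $R$-algebra through $y_k=c_1(L_k/L_{k-1})$.

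Let $p_i:\mathcal H\to\mathcal H_i$ forget the $L_k$ with $k\equiv i\bmod n$, and let $q:\mathcal H\to\mathcal H_{\rm sph}$ retain $(L_0,L)$. Put $\theta_i=p_i^*p_{i*}$. Since $p_i$ is a $\mathbf P^1$-bundle, $\theta_i$ satisfies (2). Let $\sigma$ be the pullback along $L_\bullet\mapsto L_{\bullet+1}$. Both functors commute with right convolution by the $\mathcal S_V$.

The three stacks are stratified by relative position. Each stratum is the classifying stack of an extension of a product of general linear groups by a pro-unipotent group. The pro-unipotent part does not affect cohomology [FS, VI.4.1], [S2, §5]. So by (1), $R\mathrm{Hom}(\mathbf 1,\mathbf 1\langle k\rangle)$ on a stratum is finite-dimensional and lies in degree $0$.

Following [JMW], call an object of $\mathbf M$ *even* if it is supported on finitely many strata, and its $*$- and $!$-restrictions to each stratum are finite sums of objects $\mathbf 1\langle k\rangle$.

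**Lemma 4.1.1.** *For even $P,P'$, the complex $R\mathrm{Hom}(P,P')$ is finite-dimensional and lies in degree $0$. Restriction of morphisms to an open union of strata is surjective. The functors $\theta_i$, $\sigma^{\pm1}$ and $q_*$ preserve evenness.*

*Proof.* Excision filters $R\mathrm{Hom}(P,P')$ by the complexes $R\mathrm{Hom}(i^*P,i^!P')$ on the strata. This gives the first two assertions.

Under $p_i$ or $q$, each stratum is an affine bundle over a flag bundle over a stratum of the target. Both direct images of $\mathbf 1$ along such a map are sums of objects $\mathbf 1\langle k\rangle$, and these have no extensions. Base change and excision now treat $p_{i*}$ and $q_*$. Smooth base change and purity treat $p_i^*$. Finally, $\sigma$ permutes the strata. ∎

Let $\delta$ be the unit on the closed stratum $L=L_0$. Let $\mathscr P\subset\mathbf M(\mathcal H)$ be obtained from $\delta$ in the same way as $\mathscr T$ from $\mathcal O$. Its objects are even. Let $\delta_k$ be the unit on the locus where $L_0\subset L\subset L_k$ and $L/L_0$ is a line. On this locus put $\xi=c_1(L/L_0)$.

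**Lemma 4.1.2.** *$\mathscr P$ contains the $\delta_k$ and is stable under right convolution by the $\mathcal S_V$.*

*Proof.* We have $\delta_1=\sigma\delta$. For $k<n$, the object $\delta_{k+1}$ and the class $\xi$ come from $\mathcal H_k$. Restriction followed by the Gysin map, $\delta_{k+1}\to\delta_k\to\delta_{k+1}\langle1\rangle$, is multiplication by $y_{k+1}-\xi$. This class has degree one on the fibres of $p_k$. As in Proposition 3.2.2(iv), $\delta_{k+1}$ is therefore a summand of $\theta_k\delta_k$.

Finally $\delta_n=\delta\star\mathcal S_M$, and $\delta\star\mathcal S_{\det^{\pm1}}$ is a twist of $\sigma^{\pm n}\delta$. ∎

**Lemma 4.1.3.** *Every even object $K$ on $\mathcal H_{\rm sph}$ is a summand of a finite sum of objects $\mathcal S_V\langle k\rangle$.*

*Proof.* Each $\mathcal S_V$ is even, being a summand of $q_*(\delta\star\mathcal S_V)$. Choose a stratum which is open in the support of $K$. On it, $K$ is a summand of a sum $K'$ of twists of the corresponding $\mathcal S_V$.

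By Lemma 4.1.1 there are maps $K\to K'\to K$ whose composite is the identity on that stratum. Fitting's lemma splits $K$ into a summand of $K'$ and an even object with smaller support. We conclude by induction. ∎

### 4.2 Comparison with coherent sheaves

**Theorem 4.2.1.** *There is an equivalence of graded $R$-linear categories $\mathscr P\simeq\mathscr T$, compatible with $\theta_i$, $\sigma$ and the actions of $\mathrm{Rep}\,\hat G$. It takes $\xi:\mathcal S_M\to\mathcal S_M\langle1\rangle$ to the tautological endomorphism. It takes the objects $\delta_k\langle k-n\rangle$, with their Gysin maps, to the flag $\mathcal U_\bullet$.*

*Proof.* **Step 1: a functor $\kappa:\mathscr P\to\mathscr G$.** Put $\kappa(P)=\bigoplus_k\mathrm{Hom}(\mathbf 1,P\langle k\rangle)$. For $\mu\in\mathbb Z^n$, map the stack of $n$-tuples of rank one lattices $\ell_l$ to $\mathcal H$ by
$$L_k=\bigoplus_{l\le k}t^{-1}\ell_l\oplus\bigoplus_{l>k}\ell_l\quad(0\le k\le n),\qquad L=\bigoplus_l t^{-\mu_l}\ell_l .$$
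Let $P_\mu$ be the cohomology of the pullback of $P$, defined as for $\kappa$.

We claim that $\kappa(P)$ is free, that $\kappa(P)\otimes Q=\bigoplus_\mu P_\mu\otimes Q$, and that the resulting functor to $\mathscr G$ commutes with $\sigma$ and $\theta_i$. The first two assertions hold for $\delta$. Shifting the chain replaces $(\ell_1,\dots,\ell_n)$ by $(\ell_2,\dots,\ell_n,t^{-1}\ell_1)$, which gives the formula for $\sigma$.

The projective bundle formula gives $\kappa(\theta_iP)=R\otimes_{R^{s_i}}\kappa(P)$. The module $(\theta_iP)_\mu$ is the cohomology of $P$ on a $\mathbf P^1$-bundle with two sections. These contribute $P_\mu$ and ${}^{s_i}P_{s_i\mu}$. On their complement $y_i=y_{i+1}$, so the complement contributes nothing over $Q$. The claim follows by induction.

**Step 2: full faithfulness.** We show that $\kappa$ is bijective on $\mathrm{Hom}(P,P')$ for all $P$, by induction on the construction of $P'$.

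Take $P'=\delta$. The strata are iterated affine bundles over the stack of chains, so their compactly supported cohomology is even. Hence $\kappa(P)\to P_0$ is surjective. Both Hom spaces are thus the space of degree $0$ linear forms on $P_0$.

The assertion is stable under $\sigma^{\pm1}$, twists, sums and summands. Suppose it holds for $P'$, and let $f:P\to\theta_iP'$ satisfy $\kappa(f)=0$. The adjoint map $\theta_iP\langle1\rangle\to P'$ factors through $\theta_if\langle1\rangle$, so $\kappa$ kills it. It therefore vanishes, and so does $f$. By (2), source and target of $\kappa$ on $\mathrm{Hom}(P,\theta_iP')$ have the same finite dimension. This proves bijectivity.

The categories $\mathscr P$ and $\mathscr T$ now have the same essential image in $\mathscr G$, so they are equivalent. The projective bundle formula gives $\kappa(\delta_k)=E_k$, with Gysin maps $y_{k+1}-\xi$. This proves the last assertion of the theorem.

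**Step 3: the action of $\mathrm{Rep}\,\hat G$.** The module $\kappa(P\star\mathcal S_M)$ is the cohomology of $P$ on the bundle of lines in $t^{-1}L/L$. The Chern classes of $t^{-1}L/L$ act on each $P_\mu$ as the elementary symmetric functions of the $y_k$. By Step 1 they act in the same way on $\kappa(P)$. Hence
$$\kappa(P\star\mathcal S_M)=\kappa(P)\otimes_RE_n,$$
naturally in $P$ and compatibly with $\xi$. The $l$-th coordinate line over $\mu$ has $\xi=y_l$ and gives the lattice $\mu+e_l$. So this is an isomorphism in $\mathscr G$.

It remains to compare the two actions of the transposition of $M\otimes M$. For $P=\delta$, the Satake transposition gives a non-scalar involution in $\mathrm{End}_{\mathscr G}(E_n\otimes E_n)=\mathrm{End}_{\hat G}(M\otimes M)$. It is therefore the transposition up to sign. The sign is $+$, because $\mathcal S_{\wedge^2M}$ vanishes at $2e_1$. Applying $\theta_i$ and $\sigma^{\pm1}$, which commute with cup product by the classes $\xi$, gives the same for all $P$.

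By Schur–Weyl duality, the isomorphisms for the $M^{\otimes k}$ extend monoidally to polynomial representations. Since $\det$ acts invertibly, they extend to all of $\mathrm{Rep}\,\hat G$. ∎

## 5 The categorical Langlands functor

From now on $\hat G,\mathfrak g,\tilde{\mathfrak g},\tilde{\mathcal N},\mathfrak b$ denote products of copies indexed by $\Sigma$. Likewise $R,S,\mathscr P,\mathscr T$ denote tensor products, closed under sums and summands in the case of categories. By the Künneth formula, Proposition 3.2.2(i) and (iii) and the equivalence $\mathscr P\simeq\mathscr T$ remain valid.

### 5.1 Intertwiners

A point of $Y$ gives a periodic chain of bundles at each $\infty_\tau$. So $\theta_i$ and $\sigma$ act on $\mathbf M(Y)$ and on $D(Y^{\rm dR})$, and they commute with $r$.

For $P\in\mathscr P$, define $P\star\mathcal A\in\mathbf M(Y)$ as follows. On the stack of pairs consisting of a point of $Y$ and a modification $\mathcal E'$ at the $\infty_\tau$, tensor the pullback of $P$ with the pullback of $\mathcal A$ along $\mathcal E'$. Then push forward to $Y$; this map is proper on the support. By base change, the construction commutes with $\sigma$, $q_*$, the $\theta_i$ and their adjunction maps. Let $F_d(P)$ be the restriction of $P\star\mathcal A$ to bundles of degree $d$.

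Put
$$\mathrm{Hom}^\circ(P,P')=\bigoplus_k\ \bigoplus_{V\ \rm irreducible}\mathrm{Hom}(P,P'\star\mathcal S_V\langle k\rangle)\otimes V^*.$$
If $P,P'$ correspond to $\mathcal T,\mathcal T'$, this is $\mathrm{Hom}_{\tilde{\mathfrak g}}(\mathcal T,\mathcal T')$. Send $f\otimes v^*$ to $v^*\circ\alpha_V\circ F_d(f)$. This respects composition, because $\alpha$ is monoidal.

The linear forms in $S$ are the matrix coefficients of $\xi$. They act by zero, since $\xi\star\mathcal A$ is a map $M\otimes\mathcal A\to M\otimes\mathcal A\langle1\rangle$, which vanishes by Proposition 2.2.2(iv). Make $Z$ an $S$-algebra through $0\in\mathfrak g$.

**Proposition 5.1.1.** *The following maps are isomorphisms:*
$$\mathrm{Hom}^\circ(P,P')\otimes_SZ\longrightarrow\bigoplus_kR\mathrm{Hom}(F_dP,F_dP'\langle k\rangle),\tag{3}$$
$$\bigoplus_kR\mathrm{Hom}(F_dP,F_dP'(k))\longrightarrow R\mathrm{Hom}(rF_dP,rF_dP').\tag{4}$$

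*Proof.* We treat all $d$ together. Adjunction moves the functors $\theta_i$ and $\sigma^{\pm1}$ from $P$ to $P'$, compatibly with both maps. So we may take $P=\delta=q^*\mathcal S_{\mathbf 1}$.

Put $K=q_*P'$. By adjunction again, (3) becomes
$$\mathrm{Hom}^\circ(\mathcal S_{\mathbf 1},K)\otimes_SZ\longrightarrow\bigoplus_kR\mathrm{Hom}(\mathcal A_d,K\star\mathcal A\langle k\rangle),$$
with $S$ acting by precomposition. The map (4) transforms similarly. Both maps are natural in $K$, so by Lemma 4.1.3 we may take $K=\mathcal S_V$. Both are then $V$ tensored with the maps for $K=\mathcal S_{\mathbf 1}$.

In this last case, (4) follows from Proposition 2.2.2(iv). For (3), put $h=(n!)^{|\Sigma|}$. The object $q_*\delta$ is a sum of $h$ twists of $\mathcal S_{\mathbf 1}$, while $\mathrm{Hom}^\circ(\delta,\delta)=\mathcal O(\tilde{\mathfrak g})$ is free of rank $h$ over $S$. So the non-negatively graded module $\mathrm{Hom}^\circ(\mathcal S_{\mathbf 1},\mathcal S_{\mathbf 1})$ is free of rank one, generated by the identity. Proposition 2.2.2(iv) concludes. ∎

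### 5.2 Construction

**Theorem 5.2.1.** *There is a fully faithful exact functor $\Phi:D^b_{\mathfrak X_0}(\mathrm{Coh}\,\mathfrak X)\to D(\mathrm{Bun}^{\rm la})$. Its essential image is generated by the objects $\Gamma g^*rF_0(P)$ with $P\in\mathscr P$. We have $\Phi(\mathcal O_{\mathcal B^\Sigma})=j_!(\pi\otimes W)$. For the universal flag at $\tau$ we have*
$$\Phi(\mathcal U_{\tau,k})=\Gamma g^*rF_0(\delta_{\tau,k}\langle k-n\rangle)\otimes^L_ZC_z,\tag{5}$$
*and the inclusions go to the Gysin maps.*

*Proof.* We use a standard fact. Suppose an idempotent complete stable category is generated by an additive subcategory whose mapping complexes lie in degree $0$. Then it is the category of perfect complexes over that additive category, compatibly with additive functors and tensor products.

**Step 1: a graded equivalence.** Let $\mathscr D\subset\mathbf M(Y)$ be generated by $F_0(\mathscr P)$. By Proposition 3.2.2, the objects $\mathcal T\otimes^L_SZ$ generate the graded perfect complexes on $\tilde{\mathfrak g}\times^L_{\mathfrak g}\operatorname{Spec}Z$. By base change and freeness, their graded mapping complexes are the modules $\mathrm{Hom}(\mathcal T,\mathcal T')\otimes_SZ$ in degree $0$. So (3) gives
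$$\mathrm{Perf}^{\rm gr}(\tilde{\mathfrak g}\times^L_{\mathfrak g}\operatorname{Spec}Z)\simeq\mathscr D.\tag{6}$$
By the same fact, Tate motives on $*/\mathbf T$ form the tensor category $\mathrm{Perf}^{\rm gr}(R)$. The equivalence (6) is linear over it, because (3) is $R$-linear.

**Step 2: passage to $\tilde Y$.** The direct image of the unit along $*\to*/\mathbf T$ is the algebra $C=R/R_+$. So the monad $\gamma_*\gamma^*$ on $\mathscr D$ is $-\otimes^L_RC$. The subcategory $\tilde{\mathscr D}\subset\mathbf M(\tilde Y)$ generated by $\gamma^*\mathscr D$ is the one generated by the free modules over this monad.

The functions $y_k$ form a regular sequence defining $\tilde{\mathcal N}\subset\tilde{\mathfrak g}$. Hence
$$\tilde{\mathscr D}\simeq\mathrm{Perf}^{\rm gr}(\tilde{\mathcal N}\times^L_{\mathfrak g}\operatorname{Spec}Z)=\mathrm{Perf}^{\rm gr}(\mathfrak X_0,\mathrm{Sym}(\mathfrak b[1])).\tag{7}$$
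The last equality is the Koszul resolution of the subbundle $\mathfrak n\subset\mathfrak g\otimes\mathcal O$. Its annihilator is $\mathfrak b$, placed in internal degree $1$.

**Step 3: forgetting the grading.** The functor $r$ commutes with $\gamma_*\gamma^*$, which is an iterated cone of Chern classes. So (4) also holds on $\tilde{\mathscr D}$. It says that the category generated by $r\tilde{\mathscr D}$ is the stable idempotent complete orbit category of $\tilde{\mathscr D}$ under the autoequivalence $(1)=\langle1\rangle[-2]$.

On the right of (7), consider the tensor functor $(E_k)_k\mapsto\bigoplus_kE_k[-2k]$ on graded complexes. It exhibits the same orbit category as $\mathrm{Perf}(\mathfrak X_0,\mathrm{Sym}(\mathfrak b[-1]))$.

Now $\mathfrak X$ is the total space of $\mathfrak b$ over $\mathfrak X_0$. The Koszul resolution of the zero section gives an isomorphism of differential graded algebras
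$$R\mathcal Hom_{\mathfrak X}(\mathcal O_{\mathfrak X_0},\mathcal O_{\mathfrak X_0})=\mathrm{Sym}(\mathfrak b[-1]).$$
Vector bundles on $\mathfrak X_0$ generate $D^b_{\mathfrak X_0}(\mathrm{Coh}\,\mathfrak X)$. So $R\mathcal Hom(\mathcal O_{\mathfrak X_0},-)$ identifies this category with $\mathrm{Perf}(\mathfrak X_0,\mathrm{Sym}(\mathfrak b[-1]))$, sending a bundle to the module it induces.

**Step 4: conclusion.** We have identified $D^b_{\mathfrak X_0}(\mathrm{Coh}\,\mathfrak X)$ with the subcategory of $D(\tilde Y^{\rm dR})$ generated by the $\gamma^*rF_0(P)$. By Lemma 2.3.1, this is equivalent to the subcategory of $D(Y^\sharp)$ generated by the $g^*rF_0(P)$, and $\Gamma$ embeds the latter in $D(\mathrm{Bun}^{\rm la})$. This defines $\Phi$.

By Theorem 4.2.1, the bundles $\mathcal O$ and $\mathcal U_{\tau,k}$ on $\mathfrak X_0$ correspond to $\delta$ and $\delta_{\tau,k}\langle k-n\rangle$, compatibly with $Z$. Taking the cone of $u-u(z)$ gives (5). Finally, $\Gamma g^*rF_0(\delta)=j_!(\tilde\pi\otimes W)$ by the projection formula. ∎

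**Remark 5.2.2.** The equivalences (6), taken for all degrees $d$, commute with $\theta_i$, $\sigma$ and the counits $\theta_i\to\mathrm{id}$. So tensoring with the graded pieces of the universal Hodge filtration corresponds to Iwahori–Hecke operators at $\infty_\tau$.

### 5.3 Representations associated with $\mathcal U_k$ and $\mathcal L_k$

**Proposition 5.3.1.** *The objects $\Phi(\mathcal U_{\tau,k})$ are extended by zero from $*/G^{\rm la}$. If $|\Sigma|=1$ and $W$ is trivial, the formulas of Theorem 1.3.1 hold, compatibly with the inclusions.*

*Proof.* A subsheaf of colength one in $\mathcal O(1/n)$ has degree $0$ and no positive slope, so it is trivial. The first assertion thus follows from (5) and Proposition 2.2.2(iii).

Now take $|\Sigma|=1$ and $\mathcal N=\omega_{\mathcal F\ell}$. A line $\ell\in\mathbf P=\mathbf P^{n-1}$ defines a modification of $\mathcal O^n$ of degree one. It is semistable exactly when $\ell\in\mathrm{Dr}$, and its isomorphisms with $\mathcal O(1/n)$ form the Drinfeld tower [SW]. So the pullback $A$ of $r\mathcal A_1\otimes^L_ZC_z$ to $\mathbf P$ is $\mathcal V[m]$, extended by zero.

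Let $X_k=\{(\ell,U_\bullet):\ell\subset U_k\}\subset\mathbf P\times\mathcal F\ell$. The projection $f:X_k\to\mathbf P$ is smooth and proper of relative dimension $e=N+k-n$. Consider the subcomplex
$$K_k=\omega_{\mathcal F\ell}\otimes\Omega^\bullet_{X_k/\mathcal F\ell}[-N]\ \subset\ \Omega^\bullet_{X_k}.$$
De Rham direct image along $X_k\to\mathcal F\ell$ is computed by the relative de Rham complex. Hence (5) reads
$$j^*\Phi(\mathcal U_k)=R\Gamma(X_k,K_k\otimes f^*A)[2e].$$

The trace $Rf_*\Omega^\bullet_{X_k}[2e]\to\Omega^\bullet_{\mathbf P}$ lowers the Hodge filtration by $e$. It induces an equivariant morphism of filtered differential complexes
$$Rf_*K_k[2e]\longrightarrow\Omega_{\mathbf P}^{\ge n-k}.\tag{8}$$
Its graded pieces are Serre dual to the pullback maps $\Omega^i_{\mathbf P}\to Rf_*\Omega^i_{X_k/\mathcal F\ell}$, for $0\le i\le k-1$. Up to the factor $\ell^{\otimes i}$, the fibre of such a map at $\ell$ is
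$$\wedge^i(C^n/\ell)^*\longrightarrow R\Gamma\big(\mathrm{Gr}(k-1,C^n/\ell),\wedge^i(U_k/\ell)^*\big).$$
This is an isomorphism by Bott's theorem, so (8) is an isomorphism. By transitivity of traces, it takes the Gysin maps to the inclusions. Tensoring with $A$ gives
$$j^*\Phi(\mathcal U_k)=R\Gamma_c(\mathrm{Dr},\Omega^{\ge n-k}\otimes\mathcal V)[m].$$

It remains to show that $m=n-1$. On a smooth Stein space of dimension $n-1$, compactly supported de Rham cohomology vanishes below degree $n-1$. Since $j^*\Phi(\mathcal U_n)=M\otimes\pi$, this gives $m\ge n-1$.

The transposed Hecke correspondence is $\mathcal S_{M^*}\langle1-n\rangle$. It takes $j_!\pi$ to $M^*\otimes\mathrm{JL}(\pi)[m-2n+2]$. Now $\pi$ is a summand of the compact induction of a character of $J\varpi^{\mathbb Z}$, where $J$ is a small compact open subgroup and $\varpi$ is a uniformizer. So this complex is a summand of the compactly supported de Rham cohomology of finitely many components of a Lubin–Tate space. These are Stein, so $m\le n-1$.

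The formula for $\mathcal L_k$ follows by taking cones and applying Serre duality on $\mathrm{Dr}$. ∎

## 6 Applications

### 6.1 Extension groups

**Corollary 6.1.1.** *Let $|\Sigma|=1$ and let $W$ be trivial. The functor $\Phi^{-1}j_!$ is defined and fully faithful on the subcategory of $D^{\rm la}(G)$ generated by $\pi$ and the $\Omega^i[\pi]^*$. It sends*
$$\pi\mapsto\mathcal O_{\mathcal B},\qquad\Omega^i[\pi]^*\mapsto\mathcal L_{i+1}[n-1-i].$$
*If $\Pi,\Pi'$ are two of these representations, with images $\mathcal F,\mathcal F'$, then*
$$\mathrm{Ext}^k_G(\Pi,\Pi')\cong\bigoplus_{a+b=k}H^a\big(\mathcal B,\mathcal F^\vee\otimes\mathcal F'\otimes\wedge^b(\mathfrak b\oplus\mathcal O)\big).$$

*Proof.* The functor $j_!$ is fully faithful, so Theorem 5.2.1 and Proposition 5.3.1 give the first assertions. Near $\mathcal B\times\{z\}$, the space $\mathfrak X$ is the total space of $\mathfrak b\oplus\mathcal O$. The Koszul resolution gives the formula. ∎

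For $n=2$ we have $\mathfrak b\cong\mathcal O\oplus\mathcal O(-1)^2$. The formula gives dimension $2$ for both $\mathrm{Ext}^1_G(\Omega^0[\pi]^*,\pi)$ and $\mathrm{Ext}^1_G(\pi,\Omega^0[\pi]^*)$, in agreement with [Di] and [Su].

### 6.2 Recovering the Hodge filtration

**Corollary 6.2.1.** *For any $\Sigma$ and $W$, the space $\mathrm{Hom}_G(\pi\otimes W,\Pi(x))$ is a line, and $\Pi(x)\cong\Pi(x')$ implies $x=x'$.*

*Proof.* If $\Phi(\mathcal F)$ is extended by zero, then $\mathrm{Hom}_G(j^*\Phi(\mathcal F),\Pi(x))=\mathrm{Hom}(\mathcal F,C_x)$. The case $\mathcal F=\mathcal O$ gives the first assertion.

Let $U_{\tau,\bullet}$ be the flags of $x$. The map $j^*\Phi(\mathcal U_{\tau,k})\to M\otimes\pi\otimes W$ does not depend on $x$. By Proposition 5.3.1, applying $\mathrm{Hom}_G(-,\Pi(x))$ to it gives the restriction map $M^*\to U_{\tau,k}^*$. The kernel of this map determines $U_{\tau,k}$. ∎

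Suppose $n=2$, $|\Sigma|=1$ and $W$ is trivial, and let $x$ be a line $\mathscr L\subset M$. The sequence $0\to\mathscr L\otimes\mathcal O\to\mathcal L_2\to C_x\to0$ gives
$$0\to\mathscr L\otimes\pi\to\Omega^1[\pi]^*\to\Pi(x)\to0 .$$
For $F=\mathbb Q_p$ this is the sequence of [DL] from which [Pei] starts.

## Appendix A. Deformation rings

This appendix justifies the Galois interpretation of $\mathfrak X$. It is not used in the proofs above.

**Proposition A.1.** *Let $\Sigma$ contain all embeddings. Let $D$ be a de Rham $(\varphi,\Gamma)$-module with coefficients in a sufficiently large finite extension of $\mathbb Q_p$. Suppose it has regular weights, and that its Weil–Deligne representation is the parameter of $\pi$. Let $x$ be given by its Hodge flags. After extension of scalars to $C$, its universal deformation ring $R_D$ is isomorphic to $\widehat{\mathcal O}_{\mathfrak X,(x,z)}$.*

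*Proof.* The parameter is irreducible, so $D$ has only scalar endomorphisms and $H^2(\operatorname{ad}D)=0$. Thus $R_D$ is regular of dimension $1+n^2[F:\mathbb Q_p]=\dim\mathfrak X$. A de Rham deformation is given by an unramified twist and a deformation of the flags. So the de Rham quotient of $R_D$ is $\widehat{\mathcal O}_{\mathfrak X_0,(x,z)}$.

Every Artinian deformation is almost de Rham. Its module $D_{\rm pdR}$ is free, and carries flags preserved by Fontaine's operator, which vanishes exactly when the deformation is de Rham [BHS, §§3.1–3.2]. Lift the trivialization of this module, and the coordinate $u$, from the de Rham quotient to $R_D$. We obtain a map $\widehat{\mathcal O}_{\mathfrak X,(x,z)}\to R_D$ which is an isomorphism modulo the ideal of $\mathfrak X_0$. It is therefore surjective, and the dimensions show that it is an isomorphism. ∎

## References

- [ABG] S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, *Quantum groups, the loop Grassmannian, and the Springer resolution*, J. Amer. Math. Soc. 17 (2004).
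- [ABLRS] J. Anschütz, G. Bosco, A.-C. Le Bras, J. E. Rodríguez Camargo, P. Scholze, *Analytic de Rham stacks of Fargues–Fontaine curves*, arXiv:2510.15196.
- [AG] S. Arkhipov, D. Gaitsgory, *Another realization of the category of modules over the small quantum group*, Adv. Math. 173 (2003).
- [AL] J. Anschütz, A.-C. Le Bras, *Averaging functors in Fargues' program for $\mathrm{GL}_n$*, preprint, 2021.
- [ALRS] J. Anschütz, A.-C. Le Bras, J. E. Rodríguez Camargo, P. Scholze, *Rational analytic prismatization*, arXiv:2610.27918.
- [Ao] K. Aoki, *Berkovich 2-motives and normed ring stacks*, arXiv:2603.01877.
- [BB] A. Beilinson, J. Bernstein, *A generalization of Casselman's submodule theorem*, Progr. Math. 40 (1983).
- [BHS] C. Breuil, E. Hellmann, B. Schraen, *A local model for the trianguline variety and applications*, Publ. Math. IHÉS 130 (2019).
- [BM] R. Bezrukavnikov, I. Mirković, *Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution*, Ann. of Math. 178 (2013).
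- [BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. ÉNS 45 (2012).
- [Br] B. Broer, *Line bundles on the cotangent bundle of the flag variety*, Invent. Math. 113 (1993).
- [Co] P. Colmez, *Représentations de $\mathrm{GL}_2(\mathbb Q_p)$ et $(\varphi,\Gamma)$-modules*, Astérisque 330 (2010).
- [DEG] A. Dotto, M. Emerton, T. Gee, *A categorical $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$*, arXiv:2603.26887.
- [Di] Y. Ding, *Locally analytic $\mathrm{Ext}^1$ for $\mathrm{GL}_2(\mathbb Q_p)$ in de Rham non-trianguline case*, Represent. Theory 26 (2022).
- [DL] G. Dospinescu, A.-C. Le Bras, *Revêtements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique*, Ann. of Math. 186 (2017).
- [EGH] M. Emerton, T. Gee, E. Hellmann, *An introduction to the categorical $p$-adic Langlands program*, arXiv:2210.01404.
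- [FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
- [HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).
- [JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).
- [LSW] Z. Li, B. Su, Z. Wu, *Bernstein–Zelevinsky duality for equivariant vector bundles on Drinfeld spaces*, arXiv:2611.23831.
- [MR] C. Mautner, S. Riche, *Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirković–Vilonen conjecture*, J. Eur. Math. Soc. 20 (2018).
- [Pei] Y. Pei, *Revêtements du demi-plan de Drinfeld et Langlands $p$-adique catégorique*, arXiv preprint, June 2025.
- [RC] J. E. Rodríguez Camargo, *The analytic de Rham stack in rigid geometry*, preprint, 2024.
- [RJRC] J. Rodrigues Jacinto, J. E. Rodríguez Camargo, *Solid locally analytic representations*, preprint, 2023.
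- [S1] P. Scholze, *Berkovich motives*, preprint, 2024.
- [S2] P. Scholze, *Geometrization of the local Langlands correspondence, motivically*, arXiv:2501.07944.
- [S3] P. Scholze, *Geometrization of the real local Langlands correspondence*, lecture notes, 2024.
- [Su] B. Su, *On the locally analytic $\mathrm{Ext}^1$-conjecture in the $\mathrm{GL}_2(L)$ case*, preprint, 2025.
- [SW] P. Scholze, J. Weinstein, *Moduli of $p$-divisible groups*, Cambridge J. Math. 1 (2013).
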